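\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\def\D{\mathbb D}
\def\U{\mathbf U}
\def\V{\mathbf V}
\def\RR{\mathcal R}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\loss}{loss}

\begin{document}
\begin{center}
{\large Quasi-conformal rigidity of rational maps\\ with disconnected Julia sets}\\[2mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For a rational map with disconnected Julia set, we reduce the rigidity problem to the finitely many periodic Julia components that contain critical points. A topological conjugacy that is quasi-conformal on the Fatou set and on these components is quasi-conformal, and every invariant line field is supported on their iterated preimages. Nothing is assumed about the Fatou set, critical recurrence, or the topology of the wandering components. The main tool is an a priori bound for multiply connected puzzle pieces, obtained by transporting area forms.
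\end{abstract}

\section{Introduction}

This article concerns the following pair of questions.

\medskip
\noindent{\bf Rigidity problem.} If a topological conjugacy between rational maps is quasi-conformal (qc) on the Fatou set, is it qc everywhere? Can a Julia set carry an invariant line field, outside the Latt\`es examples?
\medskip

For finitely renormalizable polynomials without neutral cycles, qc rigidity is due to Yoccoz in degree two, to Avila, Kahn, Lyubich and Shen \cite{AKLS} in the unicritical case, and to Kozlovski and van Strien \cite{KS} in general. Peng and Tan \cite{PT} studied proper maps $\U\to\V$ between finite unions of Jordan domains, allowing periodic critical components in the filled Julia set. They proved that a qc conjugacy defined off that set extends, provided that it has uniformly qc extensions into the puzzle pieces around those components and around their critical preimages.

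Beyond polynomials, the closest results are the following.\\
(i) Rigidity \cite{Zh} and absence of line fields \cite{YZ} for Cantor Julia sets.\\
(ii) Rigidity for Newton maps \cite{DS} and for simple parabolic maps \cite{GGP}.\\
(iii) Zeng's theorem \cite{Ze} that a wandering Julia component which meets the boundary of a Fatou component is a point.

A general rational map has wandering Julia components that are buried and separate the sphere \cite{Mc}. Their topology is understood for geometrically finite maps \cite{PiT}, and partly for cubic maps \cite{CPY}. The puzzle pieces around them are not disks. A map between two such pieces can have few critical points and arbitrarily large degree, so the usual argument with the enhanced nest \cite{KSS} and the Kahn--Lyubich Covering Lemma \cite{KL} does not apply. We know of no earlier rigidity result that allows recurrent critical points in such components.

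Here we extend the theorem of Peng and Tan, whose maps are qc conjugate to restrictions of polynomials, to \emph{all} rational maps with disconnected Julia set. The criterion we obtain is necessary and sufficient, it imposes quasi-conformality on the Julia set only at the periodic critical components, and it gives the exact dilatation. As a consequence, the conjecture on invariant line fields reduces to connected Julia sets.

There are two limitations. Unlike \cite{PT}, we assume that the conjugacy extends continuously to the Julia set. This cannot be dropped (Example \ref{ex}), and we do not show that it follows from a combinatorial equivalence. Also, we prove nothing inside the periodic critical components, where the problem is the open one for connected Julia sets.

Our method is to construct return maps between disks, to which \cite{KS,PT} apply. The new ingredient is the a priori bound of subsection 5.3. Its scheme, that degeneration at a deep level forces greater degeneration at an earlier level, comes from \cite{KL,KS}. Following area along an injective orbit, at a bounded cost for the critical points, is an idea of Ye \cite{Ye}; see also Lim \cite{Lim}, and Drach's area proof of the Covering Lemma \cite{Dr}. We use log-subharmonic densities in place of hyperbolic area. The nice disks of subsection 5.1 follow a construction of Rivera-Letelier \cite{R}.

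Section 2 contains the statements. In section 3 we reduce Theorem 2.1 to Main Proposition, and in section 4 we deduce Theorems 2.2 and 2.3. Section 5 proves Main Proposition. The appendix gives the application to line fields and the example.

\section{Statement}

\begin{center}\fbox{\parbox{0.85\textwidth}{{\bf The set-up.} $f$ is a rational map of degree $d\ge2$ whose Julia set $J$ is disconnected.}}\end{center}

The map $f$ sends each component of $J$ onto a component. A component is \emph{critical} if it contains a critical point, and \emph{wandering} if its images are pairwise distinct. Let $\RR_f$ be the union of the components that are eventually mapped to a periodic critical component. A \emph{disk} is a simply connected domain, and $D(z,r)$ denotes a round spherical disk.

\begin{definition}
(1) A \emph{pullback} of order $k$ of a domain $V$ is a component $W$ of $f^{-k}(V)$. Its \emph{criticality}, also called the criticality of $f^k:W\to V$, is the number of pairs $(j,c)$ with $0\le j<k$ and $c$ a critical point of $f$ in $f^j(W)$.

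(2) A point $x\in J$ is \emph{conical} if there are $r>0$, $N$, and arbitrarily large $n$ such that the pullback of order $n$ of $D(f^n(x),r)$ containing $x$ has criticality at most $N$. Preimages of conical points are conical.

(3) A \emph{Cantor map} is a proper holomorphic map $\Theta:\U\to\V$, where $\U\Subset\V$ are finite unions of smooth Jordan domains with disjoint closures, with the following properties. The non-escaping set $K_\Theta$ contains all critical points, each component of $\V$ contains at most one critical component of $K_\Theta$, and no critical component of $K_\Theta$ is periodic. It is \emph{induced by $f$} if each branch is an iterate of $f$ and $K_\Theta\subset J$.
\end{definition}

\begin{theorem}\label{dec}
There is a countable family of Cantor maps $\Theta$ induced by $f$ such that every point of $J\setminus\RR_f$ is conical, or is eventually mapped to a parabolic periodic point, or is eventually mapped into one of the sets $K_\Theta$.
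\end{theorem}

\begin{theorem}\label{lf}
Up to a null set, every invariant line field on $J$ is supported in $\RR_f$. In particular, the union of the wandering components carries none.
\end{theorem}

\begin{theorem}\label{rig}
Let $H$ be a qc conjugacy from the Fatou set of $f$ onto that of a rational map $g$. Then $H$ extends to a qc conjugacy of the sphere if and only if

(i) $H$ extends to a homeomorphism $h$ of the sphere, and

(ii) for each periodic critical component $K$ of $J$, there is a qc map $\phi_K$ on a neighborhood of $K$ with $\phi_K=h$ on $K$.

In that case $\bar\partial h=0$ a.e.\ on $J\setminus\RR_f$. The maximal dilatation of $h$ is the largest of the dilatation of $H$ and the essential suprema over $K$ of the dilatations of the $\phi_K$.
\end{theorem}

\begin{corollary}
Suppose that no periodic component of $J$ is critical. Then $J$ carries no invariant line field, and a topological conjugacy from $f$ to a rational map that is qc (resp.\ conformal) on the Fatou set is qc (resp.\ M\"obius).
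\end{corollary}

We use the case of Jordan domains in the following form.

\begin{thmA}
Let $\Theta:\U\to\V$ and $\tilde\Theta:\tilde\U\to\tilde\V$ be Cantor maps.

(a) {\rm\cite{KS}, see also \cite{CDKS,QY,YZ}.} $K_\Theta$ is totally disconnected and carries no invariant line field.

(b) {\rm\cite[Theorem 2.3]{PT}.} Let $h_0,h_1:\V\to\tilde\V$ be orientation preserving homeomorphisms, isotopic rel $\partial\V\cup K_\Theta$, such that $h_1(\U)=\tilde\U$, $h_0\circ\Theta=\tilde\Theta\circ h_1$ on $\U$, and $h_1$ is qc on $\V\setminus\U$. Then the successive lifts $h_n$ stabilize on $\V\setminus K_\Theta$, and their limit extends to a qc conjugacy $\V\to\tilde\V$.
\end{thmA}

\section{Proof of Theorem \ref{dec}}

We use Sullivan's theorem and the classification of periodic Fatou components. Let $Z$ be a forward invariant open set made of small disks around the attracting cycles, attracting petals in the immediate parabolic basins, and all Siegel disks and Herman rings. Every orbit in the Fatou set enters $Z$. The complement of $Z$ has finitely many components, and $\overline Z$ meets only periodic components of $J$.

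Call an open set $O$ \emph{clean} if $\partial O\cap J=\emptyset$. A compact union of components of $J$ has arbitrarily small clean neighborhoods. For clean $O$ put
$$\Gamma(O)=\overline{\textstyle\bigcup_{n\ge0}f^n(\partial O)}.$$
This set is forward invariant and meets $J$ only in parabolic cycles.

An open set $\mathbf D$ is \emph{nice} if each pullback of a component of $\mathbf D$ is contained in $\mathbf D$ or disjoint from it. Two such pullbacks that meet are then nested, with the one of higher order inside. Hence each pullback is itself nice. A component of the complement of $\Gamma(O)$ is nice. The next lemma is standard, and it applies with the same proof to the map $\Psi$ of section 5.

\begin{lemma}\label{gap}
Let $\mathbf D$ be nice.

(1) Let $n$ be the least positive integer with $f^n(z)\in\mathbf D$. Then the pullbacks $W_j\ni f^j(z)$, $0\le j<n$, of the component containing $f^n(z)$ are pairwise disjoint.

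(2) Suppose that the orbit of $x$ visits $\mathbf D$ infinitely often, with unbounded gaps between visits. Then there are arbitrarily large $n$ such that $f^n(x)\in\mathbf D$ and the pullbacks of its component along the orbit of $x$ meet each critical point at most twice.
\end{lemma}

\begin{proof}
(1) If $W_j$ meets $W_{j'}$ with $j<j'$, then $W_j\subset W_{j'}$. So $f^{j+n-j'}(z)\in\mathbf D$, contrary to the choice of $n$.

(2) Take a point $z$ of the orbit whose first positive entry time $k$ is large, and let $W\ni z$ be the corresponding pullback. Let $t\ge0$ be least with $f^t(x)\in W$. Apply (1) to $\mathbf D$ and to $W$, and take $n=t+k$.
\end{proof}

The components of $J$ form a compact metrizable space on which $f$ acts continuously. For $x\in J$, let $\Omega(x)$ be the $\omega$-limit set of the component of $x$ in this space.

\begin{lemma}\label{tri}
Suppose that $x\in J\setminus\RR_f$ is not conical and is never mapped to a parabolic point. Then $\Omega(x)$ is an infinite minimal set containing a critical component.
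\end{lemma}

\begin{proof}
Suppose that $\Omega(x)$ contains no critical component. Then a tail of the orbit of $x$ lies in a clean set $O$ without critical points. An orbit in $J$ cannot converge to a parabolic cycle without landing on it, so the orbit has a limit point $y$ that is not parabolic. A small disk around $y$ misses $\Gamma(O)$, so its pullbacks miss $\partial O$. Its pullbacks along the tail therefore lie in $O$, and $x$ is conical. This is a contradiction.

Suppose that $\Omega(x)$ is finite, hence a union $K_1\cup\dots\cup K_p$ of periodic components. Let $Y_n(K_i)$ be the component of the complement of $f^{-n}(Z)$ containing $K_i$. These continua decrease to $K_i$, and each is a neighborhood of $K_i$ in $J$. Fix $n$ so large that the $Y_n(K_i)$ are disjoint and $K_i$ is the only component of $f^{-1}(\bigcup K_j)$ in $Y_n(K_i)$. Each component of $f^{-1}(Y_m(K_j))$ maps onto $Y_m(K_j)$, so it contains a component of $f^{-1}(K_j)$. For $m\ge n$, a point of $\bigcup Y_n(K_i)$ whose image is in $\bigcup Y_m(K_i)$ thus lies in $\bigcup Y_{m+1}(K_i)$. A tail of the orbit lies in $\bigcup Y_n(K_i)$, hence by induction in $\bigcup K_i$. So $x$ lands on a cycle of components, and this cycle is $\Omega(x)$. Then $x\in\RR_f$, again a contradiction.

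Thus $\Omega(x)$ is infinite. Choose $K\in\Omega(x)$ outside the finitely many cycles of components that contain parabolic points. Let $O$ be a small clean neighborhood of $K$, and let $Q\subset O$ be the component of the complement of $\Gamma(O)$ containing $K$. The set $Q\cap J$ is compact. Since $x$ is not conical, Lemma \ref{gap} shows that its orbit visits $Q$ with bounded gaps. So the orbit of every member of $\Omega(x)$ meets $Q$. As $O$ is arbitrary, $K$ lies in the closure of every orbit in $\Omega(x)$. It follows that $\Omega(x)$ contains no periodic component. The argument therefore applies to every $K\in\Omega(x)$, and $\Omega(x)$ is minimal.
\end{proof}

\begin{main}
Let $\Omega$ be an infinite minimal set of components of $J$. There is a countable family of Cantor maps $\Theta$ induced by $f$ such that every $x\in J$ with $\Omega(x)=\Omega$ is conical or is eventually mapped into some $K_\Theta$.
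\end{main}

The proof is given in section 5. Only finitely many minimal sets contain a critical component, so Theorem \ref{dec} follows from Lemma \ref{tri} and Main Proposition.\qed

\section{Proof of Theorems \ref{lf} and \ref{rig}}

Hyperbolic metrics have curvature $-1$. For a domain $P$ we write $\lambda_P$, $d_P$ and $B_P(z,t)$ for the metric, the distance and the balls. Fix $\delta>0$ such that distinct critical values of $f$ are more than $\delta$ apart, and such that on $D(c,\delta)$, for each critical point $c$, the map $f$ is a function of $w^{\deg_cf}$ in some conformal coordinate $w$ centered at $c$.

\begin{lemma}\label{bl}
Let $G:\D\to\D$ be proper of degree at most $q$. Then $G^{-1}(B_\D(0,t))$ is covered by the balls of radius $\tau$ around the zeros of $G$, where $\tau=\tau_q(t)\le t+\log 2q$ and $\tau\to0$ as $t\to0$. Its components have diameter at most $2q\tau$.
\end{lemma}

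\begin{proof}
If $|G(z)|<r$, then one Blaschke factor of $G$ has modulus less than $r^{1/q}$ at $z$. Moreover $1-r^{1/q}\ge(1-r)/q$.
\end{proof}

\begin{lemma}\label{disks}
Let $B_0\supset\dots\supset B_N\ni f^k(x)$ be disks, and let $B_i^j$ be the pullback of $B_i$ of order $k-j$ containing $f^j(x)$. Assume that $B_0^0$ has criticality at most $N$. Assume also that $B_{i+1}^j$ has spherical diameter less than $\delta$ whenever $B_i^j$ is a disk mapped with degree at most $d^N$. Then $B_N^0$ is a disk mapped with degree at most $d^N$.
\end{lemma}

\begin{proof}
We show by descending induction on $j$ that if exactly $i$ of the sets $B_0^j,\dots,B_0^{k-1}$ contain critical points, then $B_i^j$ is a disk mapped with degree at most $d^i$. If $B_0^{j-1}$ contains no critical point, then $B_i^j$ lifts univalently. Otherwise, $B_{i+1}^j$ is a disk, as a pullback of a disk by a proper map between disks. It contains at most one critical value of $f$, so $B_{i+1}^{j-1}$ is a disk.
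\end{proof}

\begin{lemma}\label{con}
The conical points form a null set. If a homeomorphism $h$ conjugates $f$ to a rational map $g$, then at each conical point $x$
\begin{equation}\label{hk}
\liminf_{r\to0}\frac{\big(\diam h(D(x,r))\big)^2}{\area h(D(x,r))}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Fix two cycles of period at least $3$. A small disk misses one of them, and so do its pullbacks. Their hyperbolic metrics therefore dominate a fixed multiple of the spherical metric. By Lemma \ref{bl}, we can apply Lemma \ref{disks} to concentric disks around $f^n(x)$ with rapidly decreasing radii independent of $n$. After passing to a subsequence, we get a small disk $B$ and disks $D_n\ni x$ such that $f^n:D_n\to B$ is proper of bounded degree and $f^n(x)$ tends to the center of $B$.

Let $\psi_n:(\D,0)\to(D_n,x)$ be Riemann maps. They form a normal family, and since $x\in J$ every limit is constant. By Lemma \ref{bl}, a subsequence of $G_n=f^n\circ\psi_n$ has a non-constant limit. As $J$ is nowhere dense, Koebe's theorem shows that the Fatou set fills a definite proportion of arbitrarily small disks centered at $x$. So $x$ is not a density point of $J$.

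Take Riemann maps $\tilde\psi_n:(\D,0)\to(h(D_n),h(x))$ and put $k_n=\tilde\psi_n^{-1}\circ h\circ\psi_n$. Then $(g^n\circ\tilde\psi_n)\circ k_n=h\circ G_n$. By the Schwarz lemma, the uniform continuity of $h^{\pm1}$ and Lemma \ref{bl}, the maps $k_n^{\pm1}$ send $\{|z|<r\}$ into $\{|z|<\omega(r)\}$, where $\omega(r)<1$ is independent of $n$ and tends to $0$ with $r$. Choose $D(x,r_n)$ between $\psi_n(\{|z|<1/100\})$ and $\psi_n(\{|z|<1/2\})$. Its image under $h$ lies between the $\tilde\psi_n$-images of two fixed disks around $0$, and Koebe's theorem gives (\ref{hk}).
\end{proof}

The following criterion combines the Bers--Rickman lemma with an argument of Heinonen and Koskela \cite{HK}; compare the criterion in \cite{KSS}.

\begin{lemma}\label{crit}
Let $h$ be an orientation preserving homeomorphism of the sphere. Suppose that the sphere is the union of a countable set, a null set $S$ on which (\ref{hk}) holds, and countably many Borel sets $E_i$. Suppose that $h=\phi_i$ on $E_i$, where $\phi_i$ is qc near $E_i$ and has dilatation at most $K$ a.e.\ on $E_i$. Then $h$ is $K$-qc, and $Dh=D\phi_i$ a.e.\ on $E_i$.
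\end{lemma}

\begin{proof}
Normalize $h(\infty)=\infty$ and work in a square. Let $S_m$ be the part of $S$ where the lower limit in (\ref{hk}) is less than $m$, and let $O\supset S_m$ be open of small area. By Besicovitch's theorem, $S_m$ is covered with bounded overlap by round disks $D_j\subset O$ with $(\diam hD_j)^2\le m\area hD_j$. For the horizontal lines $\ell_y$,
$$\int\sum_{D_j\cap\ell_y\ne\emptyset}\diam hD_j\;dy\le\sum_j\diam D_j\,\diam hD_j\le C\sqrt{m\area O\,\area hO}.$$
Letting $\area O\to0$, we see that $h(\ell\cap S)$ has zero length for almost every horizontal line $\ell$.

We may take the $E_i$ disjoint. Put $\psi=\|D\phi_i\|$ on $E_i$ and $\psi=0$ elsewhere. The Jacobian of $\phi_i$ integrates over a subset of $E_i$ to the area of its image under $h$, so $\psi\in L^2_{\rm loc}$. On almost every horizontal line all the $\phi_i$ are locally absolutely continuous. For each segment $I$ of such a line, $h(I)$ then has length at most $\int_I\psi$. The same holds for vertical lines, so $h\in W^{1,2}_{\rm loc}$. Hence $Dh=D\phi_i$ a.e.\ on $E_i$, and these sets cover almost every point.
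\end{proof}

\begin{lemma}\label{box}
Let $\Theta:\U\to\V$ be a Cantor map induced by $f$, and let $h$ be an orientation preserving conjugacy from $f$ to $g$. Then $h$ agrees on $K_\Theta$ with a qc map $\phi$ defined on $\V$, and $\bar\partial\phi=0$ a.e.\ on $K_\Theta$.
\end{lemma}

\begin{proof}
The map $\tilde\Theta=h\circ\Theta\circ h^{-1}$ is holomorphic. In each component of $h(\V)$ choose a slightly smaller smooth Jordan domain, so that their union $\tilde\V$ contains $h(\overline\U)$. With $\tilde\U=\tilde\Theta^{-1}(\tilde\V)$, the map $\tilde\Theta:\tilde\U\to\tilde\V$ is a Cantor map.

Deform $h$, through embeddings $\overline\V\to h(\overline\V)$ equal to $h$ on $\overline\U$, to a homeomorphism $h_0:\overline\V\to\overline{\tilde\V}$ that is a diffeomorphism on the boundary. The critical values lie in $\U$. So this isotopy lifts to one of embeddings $\overline\U\to h(\overline\U)$, stationary on $K_\Theta$, which ends at a map $h_1$ with $\tilde\Theta\circ h_1=h_0\circ\Theta$. By isotopy extension, $h_1$ extends to $\overline\V$ in the isotopy class of $h_0$ rel $\partial\V\cup K_\Theta$. We can make it a diffeomorphism on $\overline\V\setminus\U$.

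Theorem A(b) gives a qc conjugacy $\phi$. All the lifts $h_n$ equal $h$ on $K_\Theta$, so $\phi$ maps each puzzle piece containing $x\in K_\Theta$ to the one containing $h(x)$. By Theorem A(a), the pieces shrink to points, so $\phi=h$ on $K_\Theta$, and the invariant Beltrami coefficient of $\phi$ vanishes a.e.\ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lf}]
By Theorem \ref{dec} and Lemma \ref{con}, almost every point of $J\setminus\RR_f$ is mapped into one of countably many sets $K_\Theta$. An invariant line field whose support meets $J\setminus\RR_f$ in positive area would restrict to a $\Theta$-invariant line field on one of them. This contradicts Theorem A(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rig}]
The conditions are clearly necessary. Assume (i) and (ii). The Fatou set is dense, so $h$ is a conjugacy. Let $E$ be a periodic critical component or one of the sets $K_\Theta$, and let $\phi$ be given by (ii) or by Lemma \ref{box}. Near a point of $f^{-n}(E)$ that is not critical for $f^n$, the map $h$ agrees on $f^{-n}(E)$ with $g^{-n}\circ\phi\circ f^n$, for a local branch of $g^{-n}$. Countably many such neighborhoods suffice. Apply Lemma \ref{crit} to these sets and the Fatou set, with $S$ the conical set. By Theorem \ref{dec}, only countably many points remain. The formula for $Dh$ gives the assertions on the dilatation.
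\end{proof}

\section{Proof of Main Proposition}

Let $X$ be the union of the members of $\Omega$. It is compact, forward invariant and nowhere dense, and all of its components are wandering. Put $b=2d-2$.

\subsection{Reduction of Main Proposition}

\begin{proposition}\label{bc}
There are a hyperbolic domain $V$ with $V\cap X\neq\emptyset$ and $\partial V\cap X=\emptyset$, a map $\Psi:\mathbf W\to V$, a number $T>0$ and finitely many points $v_i\in V$ with the following properties. Distances are those of $V$.

(1) $\mathbf W\Subset V$ is a finite union of disjoint domains covering $X\cap V$, each mapped properly onto $V$ by an iterate of $f$. The non-escaping set $K_\Psi$ lies in $J$, and the critical points of $\Psi$ lie in wandering components of $J$.

(2) The $v_i$ are more than $100T$ apart, and every critical value of $\Psi$ lies in some ball $B(v_i,T)$.

(3) Balls of radius at most $20T$ are disks, and so are the components of their preimages.

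(4) If $A\subset V$ is connected and $\diam A\le10T$, then each component of $\Psi^{-1}(A)$ has diameter at most $T$.
\end{proposition}

\begin{proof}[Proof of Main Proposition]
In this proof pullbacks are taken under $\Psi$. Put $\mathbf B=\bigcup B(v_i,4T)$ and $\mathcal U_n=\bigcup_{j=1}^n\Psi^{-j}(\mathbf B)$. If the components of $\mathcal U_n$ have diameter at most $T$, then by (2) those of $\mathbf B\cup\mathcal U_n$ have diameter at most $10T$. By (4), those of $\mathcal U_{n+1}$ have diameter at most $T$. Hence the same bound holds for $\mathcal U=\bigcup\mathcal U_n$.

The component of $B(v_i,2T)\cup\mathcal U$ containing $v_i$ lies in $B(v_i,3T)$. Fill its holes in this ball to get a disk $\Delta_i$, and put $\mathbf D=\bigcup\Delta_i$. Since $\partial\mathbf D\cap\mathcal U=\emptyset$, every pullback of positive order of a ball $B(v_j,4T)$ is contained in $\mathbf D$ or disjoint from it. So $\mathbf D$ is nice, and its pullbacks of positive order that meet $\mathbf D$ are compactly contained in it. They are disks, by (3) and (4).

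Let $\Omega(x)=\Omega$. The $f$-orbit of $x$ accumulates only on $X$ and enters $V$ infinitely often. By (1), we may replace $x$ by an iterate in $K_\Psi$. To prove that $x$ is conical, it suffices to find arbitrarily large $n$ for which the pullbacks of $B(\Psi^n(x),T)$ along the orbit meet the critical points of $\Psi$ a bounded number of times. There are three cases.

\emph{Case 1. The $\Psi$-orbit of $x$ visits $\mathbf D$ finitely often.} The pullbacks of $B(\Psi^n(x),T)$ have diameter at most $T$. Along the tail of the orbit they contain a point outside $\bigcup B(v_i,2T)$, hence no critical value. So $x$ is conical.

\emph{Case 2. It visits $\mathbf D$ infinitely often, with unbounded gaps.} Take $n$ as in Lemma \ref{gap}(2). Let $n'>n$ be the time of the next visit, say to $\Delta_j$. Pull back $B(v_j,4T)\supset B(\Psi^{n'}(x),T)$ along the orbit. At times strictly between $n$ and $n'$ the pullbacks miss $\mathbf D$, so they contain no critical value. At time $n$ the pullback lies in $\mathbf D$. The total number of critical passages is thus bounded, and $x$ is conical.

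\emph{Case 3. It visits $\mathbf D$ infinitely often, with gaps at most $M$.} Then an iterate of $x$ is non-escaping for $\Theta_M$, the first return map to $\mathbf D$ restricted to its finitely many branches of return time at most $M$. Shrink the $\Delta_i$ to smooth Jordan domains that contain the critical values and the closures of the branch domains, and whose boundaries avoid the critical orbits. Then restrict to a deep preimage of their union, so as to remove the escaping critical points and separate the critical components. The non-escaping set does not change. By (1) it lies in $J$ and has no periodic critical component. So we obtain a Cantor map induced by $f$, one for each $M$.
\end{proof}

\subsection{Pieces with large injectivity radius}

Let $s\ge1$ be a large parameter. \emph{No constant below depends on $s$.} We will impose finitely many lower bounds on $s$, all depending only on $f$. Choose a clean neighborhood $O$ of $X$ such that:

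(O1) $\overline O\cap\overline Z=\emptyset$, and every critical point in $\overline O$ belongs to $X$;

(O2) every holomorphic map $\D\to O$ sends hyperbolic balls of radius $s$ to sets of spherical diameter less than $\delta$.

\noindent Property (O2) holds for all small $O$ by Montel's theorem, since $X$ has no interior.

\begin{definition}
A smoothly bounded domain $V$ is \emph{admissible} if $V\cap X\ne\emptyset$, $\partial V\cap X=\emptyset$, all pullbacks of $V$ that meet $X$ lie in $O$, and each of them of positive order is compactly contained in $V$ or has closure disjoint from $\overline V$.
\end{definition}

By (O1), the critical values of the maps from these pullbacks onto $V$ lie in $X$. These pullbacks are again admissible. By minimality, every point of $X\cap V$ returns to $V$. The corresponding pullbacks of $V$ are finite in number and have disjoint closures. Let $F$ be the first return map on their union. The argument of Lemma \ref{gap}(1) shows that each branch of $F$ has criticality at most $b$. Each critical value of $F$ is the first entry into $V$ of a critical orbit of $f$, so $F$ has at most $b$ critical values in all.

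A \emph{$k$-th return domain} is a component of $F^{-k}(V)$ that meets $X$. The closures of a nested sequence of such domains intersect in a continuum whose orbit avoids $Z$, hence in a subset of one component of $J$. As $V$ contains infinitely many members of $\Omega$, the number of $k$-th return domains tends to infinity with $k$. In particular $F$ has at least two branches.

\begin{lemma}\label{start}
There is an admissible domain $V_0$ with injectivity radius at least $s$.
\end{lemma}

\begin{proof}
For $K\in\Omega$, let $P_n(K)$ be the component of the complement of $f^{-n}(\Gamma(O))$ containing $K$. These domains lie in $O$, and their closures decrease to $K$ by (O1). By compactness there is $r$ with $P_r(K)\Subset P_0(K)$ for all $K$. Pulling back, $P_{n+r}(K)\Subset P_n(K)$ for all $n$. Take $Q=P_n(K)$ so deep that $f^j(Q)\cap Q=\emptyset$ for $0<j<r$. The finitely many first return domains of $Q$ that meet $X$ are compactly contained in $Q$. Any smoothly bounded domain $V\Subset Q$ containing their closures is admissible.

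For a $k$-th return domain $W$ of $V$, let $\widehat W$ be the union of $W$ and its complementary components that lie in $V$. If some $\widehat W$ is a disk, take a minimal such disk. It contains no other $k$-th return domain. Otherwise the $\widehat W$ are disjoint and incompressible in $V$, and all but at most $|\chi(V)|$ of them are annuli. Essential loops in $V$ have spherical length bounded below, so the sum of the moduli of these annuli is bounded independently of $k$. For large $k$, one of them has modulus at most $\pi/(2s)$. In both cases we get $V_0=\widehat W$ with injectivity radius at least $s$ and with $V_0\cap X=W\cap X$.

It remains to check admissibility. The closed disks added to $W$ miss $X$, so they lift univalently. A pullback $Y'$ of $V_0$ that meets $X$ is therefore a pullback $Y$ of $W$ together with closed disks that miss $X$. Suppose that $Y'$ has positive order and that $\overline{Y'}$ meets $\overline{V_0}$. Then $Y'\subset V$, since $V$ is admissible. If $Y\Subset W$, the added disks lie in $\widehat W$, so $Y'\Subset V_0$. If not, $\overline Y\cap\overline W=\emptyset$. As $Y$ meets $X$, it does not lie in a filled hole of $W$, so $\overline Y\cap\overline{V_0}=\emptyset$. Then $V_0$ lies in one of the disks added to $Y$, which is impossible because $V_0$ meets $X$.
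\end{proof}

From now on a \emph{piece} is a pullback of $V_0$ that meets $X$.

\begin{lemma}\label{balls}
(1) Every piece has injectivity radius at least $s$.

(2) For all $t,N$ there is $C(t,N)$ such that the following holds for large $s$. Let $G=f^k:P\to Q$ be a proper map between pieces, of criticality at most $N$. Then each component of $G^{-1}(B_Q(y,t))$ is a disk, is mapped with degree at most $d^N$, and has diameter at most $C(t,N)$ in $P$.
\end{lemma}

\begin{proof}
(1) We use induction on the order. A loop in $P$ of length less than $2s$ is mapped by $f$ into an embedded ball of radius $s$ in $f(P)$. By (O2) this ball contains at most one critical value, so the components of its preimage are disks. Hence the loop is contractible in $P$.

(2) Apply Lemma \ref{disks} to $B_i=B_Q(y,t+1+N-i)$. Its hypothesis holds for large $s$ by Lemma \ref{bl} and (O2). Another application of Lemma \ref{bl} bounds the diameter.
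\end{proof}

\subsection{The a priori bound}

Let $\rho$ be a non-negative area form of finite mass $\|\rho\|$ on a domain $P$. Let $G:R\to Q$ be proper and holomorphic, with $R\subset P$. Define $G_\vee\rho$ on $Q$ as the pointwise \emph{maximum} of $\varphi^*\rho$ over the local inverse branches $\varphi$ of $G$. This operation is monotone in $\rho$ and respects composition. The mass $\|G_\vee\rho\|$ is the maximum of $\rho(E)$ over the Borel sets $E\subset R$ on which $G$ is injective. Hence
$$\loss(\rho,G):=\|\rho\|-\|G_\vee\rho\|=\min_E\rho(P\setminus E)$$
is also monotone in $\rho$.

Call $\rho$ a \emph{density} if it is locally $e^u|dz|^2$ with $u$ subharmonic. If $G$ is unbranched, $G_\vee$ takes densities to densities. Critical points create poles, and the next three lemmas remove them. We write $\mathcal G_P(\cdot,c)$ for the Green function of $P$.

\begin{lemma}\label{green}
For each $\tau>0$ there is $L(\tau)$ such that $\{\mathcal G_P(\cdot,c)>\tau\}\subset B_P(c,L(\tau))$ for every piece $P$ and every $c\in P$.
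\end{lemma}

\begin{proof}
Consider a smooth compact subdomain of $P$ with area $A$ and boundary length $l$. Fill the disks of $P$ in its complement. The result is a disk, or has $m$ essential boundary curves, each of length at least $2$. The isoperimetric inequality \cite[\S2.2]{BZ} gives $A\le l$ or $A\le l+4\pi m$. In both cases $A\le8l$.

Apply this to the connected set $\{\mathcal G_P>\tau\}$. The flux of $\mathcal G_P$ through its boundary is $2\pi$, so the coarea formula gives $l(\tau)^2\le-2\pi A'(\tau)$. Integrating, $A(\tau)\le128\pi/\tau$. If this set reaches distance $L$ from $c$, then Harnack's inequality gives at least $L-3$ disjoint balls of radius $1/2$ on which $\mathcal G_P>\tau/10$. This bounds $L$.
\end{proof}

\begin{lemma}\label{rep}
For each $\eta>0$ there is $\varepsilon>0$ with the following property. Let $c$ be a critical point of $f$ in a piece $P$, and let $\sigma$ be a density on $P$ with $\|\sigma\|\le1$. If $f$ is injective on a Borel set $E\subset P$ with $\sigma(P\setminus E)\le\varepsilon$, then
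$$\int_P\big(1-e^{-\mathcal G_P(\cdot,c)}\big)\,\sigma\le\eta .$$
\end{lemma}

\begin{proof}
By Lemma \ref{green}, it suffices to show that $\sigma(B_P(c,L))\le\eta/2$, where $L=L(\eta/2)$. Suppose that this fails for a sequence of data with $\varepsilon_n\to0$. Let $\pi_n:(\D,0)\to(P_n,c_n)$ be universal coverings, and write $\pi_n^*\sigma_n=e^{u_n}|dz|^2$. Each $\pi_n$ is injective on balls of radius $1$. By the sub-mean value inequality, the $u_n$ are locally uniformly bounded above. No subsequence tends to $-\infty$ locally uniformly, so the $u_n$ are bounded in $L^1_{\rm loc}$.

By (O2), $B_{P_n}(c_n,1)$ lies in the domain of the coordinate $w$ in which $f$ is a function of $w^\ell$, $\ell\ge2$. The set $E_n$ fills at most half of any round disk $\{|w|<r\}$. By Koebe's theorem for $w\circ\pi_n$, there is thus a set $S_n\subset B_\D(0,1)$, of Euclidean area at least an absolute constant $a>0$, with $\pi_n(S_n)\cap E_n=\emptyset$. Jensen's inequality gives
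$$\varepsilon_n\ge\int_{S_n}e^{u_n}\ge a\exp\big(-\|u_n\|_{L^1(B_\D(0,1))}/a\big),$$
which is bounded below. This is a contradiction.
\end{proof}

\begin{lemma}\label{poles}
For each $N$ there is $\varepsilon(N)>0$ with the following property. Let $G=f^k:P\to Q$ be a proper map between pieces, of criticality at most $N$. Let $\rho$ be a density on $P$ with $\|\rho\|\le1$ and $\|G_\vee\rho\|\ge1-\varepsilon(N)$. Then there is a density $\sigma\le G_\vee\rho$ on $Q$ with $\|\sigma\|\ge3/4$.
\end{lemma}

\begin{proof}
Let $\eta=1/(16dN)$, and let $\varepsilon=\varepsilon(N)\le1/8$ be given by Lemma \ref{rep}. Choose $E\subset P$ on which $G$ is injective, with $\rho(E)\ge1-\varepsilon$. Put $P_j=f^j(P)$, $E_j=f^j(E)$, $\sigma_0=\rho$, and
$$\sigma_{j+1}=f_\vee(\beta_j\sigma_j),\qquad \beta_j=\exp\Big(-2\sum_{c\in P_j}(\deg_cf-1)\,\mathcal G_{P_j}(\cdot,c)\Big)\le1 .$$
The function $\log\beta_j$ is subharmonic, and $\beta_j$ vanishes to the same order as $|f'|^2$ at the critical points. So $\sigma_{j+1}$ is bounded near the critical values, and it extends across them as a density. Clearly $\|\sigma_j\|\le1$ and $\sigma_k\le G_\vee\rho$.

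All preimages of a point outside $E_{j+1}$ lie outside $E_j$. Hence $\sigma_j(P_j\setminus E_j)$ does not increase with $j$, and it stays at most $\varepsilon$. Since $f$ is injective on $E_j$, Lemma \ref{rep} gives
$$\sigma_{j+1}(E_{j+1})\ge\sigma_j(E_j)-\int(1-\beta_j)\sigma_j\ge\sigma_j(E_j)-2d\eta\cdot\#\{\text{critical points in }P_j\}.$$
Therefore $\|\sigma_k\|\ge1-\varepsilon-2dN\eta\ge3/4$.
\end{proof}

For a piece $V$ with first return map $F$, define
$$\mu(V)=\inf\ \loss(\rho,F^3|_R),$$
where $R$ runs over the third return domains and $\rho$ over the densities of mass $1$ on $V$. We have $\mu(V)>0$. Indeed, there are finitely many $R$, each $R\Subset V$, and the maximum principle with the sub-mean value inequality bounds $\rho(R)$ by a constant times $\rho(V\setminus R)$.

\begin{proposition}\label{apriori}
Let $\varepsilon=\varepsilon(7b)$, which depends only on $f$. There is a piece $V$ with $\mu(V)\ge\varepsilon$.
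\end{proposition}

\begin{proof}
We build a nest starting from $V_0$. Let $F_n$ be the first return map to $V_n$. It has at least two branches, so by minimality some point of $X$ in one first return domain is mapped by $F_n$ into a different one. Let $V_{n+1}$ be the second return domain containing this point. Then $F_n^2$ maps $V_{n+1}$ properly onto $V_n$, and $F_n(V_{n+1})\cap V_{n+1}=\emptyset$. So each return to $V_{n+1}$ takes at least two returns to $V_n$. It suffices to prove
\begin{equation}\label{gain}
\mu(V_{n+2})\ge\min\{\varepsilon,\tfrac32\,\mu(V_n)\}.
\end{equation}

Write $F=F_n$. On $V_{n+2}$ we have $F_{n+1}^2=F^k$ for some $k\ge4$. Each return to $V_{n+2}$ takes at least $k$ iterates of $F$. Let $R$ be a third return domain of $V_{n+2}$. Its third return map is $F^m$ with $m\ge3k\ge k+8$.

For $i=0,1,2$, let $W_i\supset R$ be the pullback of $V_n$ under $G_i=F^{k+2+3i}$. Then $W_0=V_{n+2}\supset W_1\supset W_2$. The maps $G_0$ and $G_1$ have criticality at most $7b$. For $i=0,1$, the set $R_i=G_i(W_{i+1})$ is a third return domain of $V_n$.

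Let $\rho$ be a density of mass $1$ on $V_{n+2}$ with $\nu:=\loss(\rho,F^m|_R)<\varepsilon$. Put $\rho_i=(G_i|_{W_i})_\vee\rho$. A subset of $R$ on which $F^m$ is injective is also one on which $G_2$ is injective. Hence
$$1\ge\|\rho_0\|\ge\|\rho_1\|\ge\|\rho_2\|\ge1-\nu .$$
Also $(F^3|_{R_i})_\vee\rho_i\ge\rho_{i+1}$. So for some $i\in\{0,1\}$,
$$\loss(\rho_i,F^3|_{R_i})\le\|\rho_i\|-\|\rho_{i+1}\|\le\nu/2 .$$
Lemma \ref{poles} gives a density $\sigma\le\rho_i$ on $V_n$ of mass at least $3/4$. By monotonicity, its loss is at most $\nu/2$. Thus $\mu(V_n)\le\frac23\nu$, which proves (\ref{gain}).
\end{proof}

\begin{corollary}\label{contr}
There is $\theta<1$, depending only on $f$, such that for large $s$ the piece $V$ of Proposition \ref{apriori} satisfies $\lambda_V\le\theta\lambda_R$ on each third return domain $R$.
\end{corollary}

\begin{proof}
By the Schwarz lemma, it suffices to bound the radius $L$ of a ball $B_V(z,L)\subset R$. Fix $t$ with $\tanh^2(t/2)>1-\varepsilon$. The map $G=F^3|_R$ has at most $3b$ critical values. Consider $3b+1$ disjoint balls of radius $t+1$ along a geodesic starting at $G(z)$. One of them, $B_V(y,t+1)$, contains no critical value, and $d_V(y,G(z))\le6b(t+1)$. By Lemma \ref{balls}, $y$ has a preimage $z'$ at bounded distance from $z$ in $R$. The ball $B_V(y,t+1)$ lifts univalently, so $G$ is injective on $B_R(z',t+1)$.

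If $L$ is large, then $\lambda_R/\lambda_V$ is close to $1$ on $B_V(z',t)$, so this ball lies in $B_R(z',t+1)$. Push the normalized Euclidean area of $\D$ forward by a universal covering $(\D,0)\to(V,z')$, summing over the sheets. A sum of log-subharmonic functions is log-subharmonic, so we get a density of mass $1$ on $V$. It gives mass more than $1-\varepsilon$ to $B_V(z',t)$, on which $G$ is injective. This contradicts $\mu(V)\ge\varepsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{bc}}

Let $V$ and $\theta$ be as in Corollary \ref{contr}. Choose $t$ with $\theta_1=\theta\coth(t/2)<1$, and $k$ with $\theta_1^k\le1/100$. Put $N=3bk$, $q=d^N$ and $C=C(t,N)$. Let $\Psi$ be $F^{3k}$ on the union $\mathbf W$ of the $3k$-th return domains. Each branch has criticality at most $N$, and $\Psi$ has at most $N$ critical values in all. Property (1) follows from (O1).

Let $M$ be large in terms of $k,q,C$. One of the intervals $(M^i,M^{i+1}]$, $1\le i\le N^2$, contains no distance between two critical values of $\Psi$. Put $t_0=M^i$ and $T=Mt_0/100$. Any two critical values are at most $t_0$ or more than $100T$ apart. Choosing one point $v_i$ from each cluster gives (2). Since $T$ is bounded in terms of $f$, we may take $s$ so large that Lemma \ref{balls} applies to all radii up to $100T+C$. This gives (3). We prove (4) in two steps.

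\medskip
\emph{Step 1. If $W$ is a component of $\mathbf W$ and $d_W(z,w)\le50T$, then $d_V(z,w)\le T$.}

Let $V=W_0\supset W_1\supset\dots\supset W_k=W$, where $W_j$ is a $3j$-th return domain. Fix $j<k$ and put $G=F^{3j}:W_j\to V$. Then $R=G(W_{j+1})$ is a third return domain. Let $p\in W_{j+1}$. If the component of $G^{-1}(B_V(G(p),t))$ containing $p$ has no critical point, then at $p$
$$\lambda_{W_j}\le\coth(t/2)\,G^*\lambda_V\le\theta_1\,G^*\lambda_R\le\theta_1\lambda_{W_{j+1}} .$$
Otherwise, by Lemma \ref{balls}, $p$ is within distance $C$ in $W_j$ of a critical point of $G$.

Join $z$ to $w$ by a shortest geodesic of $W_{j+1}$. The critical points that arise along it lie in one component of $G^{-1}(B_V(G(z),51T+C))$. This is a disk mapped with degree at most $q$, so there are fewer than $q$ of them. Shortcut the geodesic once across the $C$-ball around each. We get
$$d_{W_j}(z,w)\le\theta_1\,d_{W_{j+1}}(z,w)+2qC .$$
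Hence $d_V(z,w)\le 50T/100+2kqC\le T$ for large $M$.

\medskip
\emph{Step 2. If $A\subset V$ is connected and $\diam A\le10T$, then each component of $\Psi^{-1}(A)$ has diameter at most $50T$ in the component of $\mathbf W$ containing it.}

Take $a\in A$. If $B_V(a,10T+2)$ contains no critical value, put $v=a$ and $r=10T+1$. Otherwise let $v$ be a critical value in this ball, and put $r=21T$. In both cases $A\subset B_V(v,r)$, and all critical values in $B=B_V(v,r+1)$ are within $t_0$ of $v$. In the hyperbolic metric of $B$, the ball $B_V(v,r)$ has radius at most $r+1$, and these critical values lie in $B_B(v,t_0+2)$.

Let $D$ be a component of $\Psi^{-1}(B)$. It is a disk mapped with degree at most $q$. The preimage of $B_B(v,t_0+2)$ in $D$ is connected, because this ball contains all the critical values. By Lemma \ref{bl}, the preimages of $v$ in $D$ are within $2q(t_0+2+\log2q)$ of each other. By the same lemma, each preimage of a point of $A$ is within $r+1+\log2q$ of one of them. So $\Psi^{-1}(A)\cap D$ has diameter in $D$ at most
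$$2(21T+1+\log2q)+2q(t_0+2+\log2q)\le50T$$
for large $M$. The Schwarz lemma finishes Step 2.

\medskip
The two steps give (4). This proves Proposition \ref{bc}, and with it Main Proposition.\qed

\appendix
\section{An application and an example}

\begin{corollary}
If a rational map with disconnected Julia set carries an invariant line field on its Julia set, then so does some rational map with connected Julia set and non-empty Fatou set.
\end{corollary}

\begin{proof}
By Theorem \ref{lf}, some periodic critical component $K$, of period $p$, carries an $f^p$-invariant line field. In particular $K$ is not a point. By McMullen \cite[Theorem 3.4]{Mc}, there are a rational map $g$ of degree at least two and a qc homeomorphism $\phi$ of the sphere with $\phi(K)=J(g)$ and $\phi\circ f^p=g\circ\phi$ on $K$. The derivatives of the two sides agree a.e.\ on $K$, so $D\phi$ carries the line field to a $g$-invariant one.
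\end{proof}

\begin{example}\label{ex}
Condition (i) of Theorem \ref{rig} is not automatic. Let $f(z)=z^3+\lambda z^{-3}$ with $\lambda\neq0$ small. Its Julia set is a Cantor set of circles without critical points (see \cite{Mc}). The six critical points other than $0$ and $\infty$ lie in an annular Fatou component $A$. The iterated preimages of $A$ are annuli surrounding $0$, mapped by unbranched coverings.

Let $A_1$ be a component of $f^{-1}(A)$. Put $H(z)=e^{2\pi i/3}z$ on $A_1$, lift $H$ successively to the iterated preimages of $A_1$, and let $H$ be the identity on all other Fatou components. Then $H$ is a conformal self-conjugacy of the Fatou set, and (ii) is vacuous. A homeomorphic extension would be M\"obius by Theorem \ref{rig}. It would be the identity near $\infty$ but not on $A_1$, which is impossible.
\end{example}

\end{document}
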